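\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\G{{\mathbb G}}
\def\cont{\mathfrak{c}}
\def\eps{\varepsilon}
\def\M{\mathcal M}
\def\J{\mathcal J}
\def\CC{\mathcal C}
\def\F{\mathcal F}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\title[Minimally almost periodic topologies with free flows]
{A complete description of the abelian groups having a minimally almost periodic topology with a free flow}
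\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an infinite abelian group $G$ admits a minimally almost periodic (MinAP) group topology in which it acts freely on a compact space if and only if $|G|\le 2^{2^{|mG|}}$ for every integer $m\ge1$. We also prove that an abelian group admits a MinAP group topology that is not extremely amenable if and only if it is unbounded. This decides the questions of Glasner and Pestov for each abelian group separately, including torsion groups such as the Pr\"ufer groups. The main step is the construction of a non-trivial Polish abelian MinAP group that acts freely on a compact metric space, although it contains a dense increasing union of tori.
\end{abstract}

\maketitle

We write $\T=\R/\Z$, $\Z(m)=\Z/m\Z$ and $\cont=2^\omega$. For $t\in\R$ we put $e(t)=\exp(2\pi it)$, and $\|t\|$ is the distance from $t$ to $\Z$. All groups are abelian and all group topologies are Hausdorff. For a group $G$ and an integer $m\ge1$, let
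$$
mG=\{mg:g\in G\}\quad\mbox{and}\quad G[m]=\{g\in G:mg=0\}.
$$
The group $G$ is \emph{bounded} if $mG=\{0\}$ for some $m\geq 1$, and \emph{unbounded} otherwise. The subgroup generated by a set $A$ is $\langle A\rangle$. A \emph{torus} is a topological group isomorphic to some $\T^n$.

A \emph{flow} of a topological group $G$ is a non-empty compact Hausdorff space $X$ with a continuous action of $G$. It is \emph{free} if $gx\ne x$ whenever $g\ne0$, and \emph{minimal} if all orbits are dense. Every flow contains a minimal one. As $G$ is abelian, the fixed points of a single element form a closed invariant set. So on a minimal flow each element of $G$ either acts trivially or has no fixed point.

\section{The Glasner--Pestov problem on minimally almost periodic groups}

A topological group $G$ is called
\begin{itemize}
\item[(a)] \emph{minimally almost periodic} (\emph{MinAP}) if every continuous homomorphism $G\to\T$ is trivial;
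\item[(b)] \emph{extremely amenable} if every flow of $G$ has a fixed point.
\end{itemize}
Products, dense subgroups and dense continuous homomorphic images of MinAP groups are MinAP. A MinAP group has no proper open subgroup, so it is generated by each neighbourhood of zero.

Protasov and Comfort asked which abelian groups carry a MinAP group topology. Dikranjan and Shakhmatov \cite{DS} showed that these are the groups $G$ for which each $mG$ is trivial or infinite. Their topologies come mostly from dense embeddings into powers of Hartman--Mycielski groups, that is, groups of step functions on the unit interval.

A non-trivial continuous character yields an action on $\T$ without fixed points, so (b) implies (a). Glasner \cite{Gl} asked about the converse, and Pestov asked for an example in which it fails as badly as possible.

\begin{problem}\label{P1}\cite[Questions 1 and 3]{Pe}
Is there a monothetic MinAP group that is not extremely amenable? Is there a non-trivial abelian MinAP group with a free flow?
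\end{problem}

Problem \ref{P1} is discussed in \cite{BG,CG,U} and is recorded as open in \cite{Y}. The earlier results point the other way. The standard MinAP group $L^0([0,1],\T)$ is extremely amenable by a theorem of Glasner \cite{Gl} and Furstenberg--Weiss. So are its versions over submeasures, by Farah--Solecki \cite{FS} and Sabok \cite{Sa}. Melleray and Tsankov \cite{MT} proved that a generic invariant metric on a countable unbounded group is extremely amenable. Nguyen Van Th\'e \cite{NVT} excluded Polish examples with a metrizable universal minimal flow.

We study Problem \ref{P1} in the generality of the Protasov--Comfort problem.

\begin{problem}\label{P2}
Describe the abelian groups that admit
\begin{itemize}
\item[(i)] a MinAP group topology that is not extremely amenable;
\item[(ii)] a MinAP group topology with a free flow.
\end{itemize}
\end{problem}

Examples on $\Z$ say nothing about torsion groups. Moreover, the two parts of Problem \ref{P2} turn out to have different answers.

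\section{Necessary conditions for the existence of a free flow}\label{S:nec}

We use the weak Borsuk--Ulam theorem for $p$-groups \cite{B}. It states that, for a finite $p$-group and an orthogonal representation $W$ without non-zero fixed vectors, the sphere of another such representation of large enough dimension has no equivariant map to the sphere of $W$. The sphere $S^{2k-1}$ with the scalar action of $\Z(m)$ is a free complex, so it maps equivariantly to the join of $2k$ copies of $\Z(m)$. This gives the following form of the theorem.

\begin{fact}\label{BU}
Let $m$ be a prime power, and let $W$ be a finite-dimensional real representation of $\Z(m)$ without non-zero fixed vectors. For some $n$ there is no continuous equivariant map from the $n$-fold join $\Z(m)^{*n}$ to $W\setminus\{0\}$.
\end{fact}

The idea of applying such theorems to step functions is taken from \cite{FS,Sa}.

\begin{lemma}\label{small}
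Let $G$ be a topological group and $m\ge1$. If $g\in\langle V\cap G[m]\rangle$ for every neighbourhood $V$ of zero, then $g$ acts trivially on every minimal flow of $G$.
\end{lemma}

\begin{proof}
Each primary component of $g$ is a multiple of $g$, and it satisfies the hypothesis with the corresponding prime power in place of $m$. So we may assume that $m$ is a prime power. Suppose that $g$ has no fixed point in a flow $X$. By compactness there is a continuous $F:X\to\R^k$ with $|F(gx)-F(x)|\ge1$ for all $x$. Let $W$ be the space of families $(y_j)_{j\in\Z(m)}$ in $\R^k$ with zero sum, with the cyclic shift, and take $n$ from Fact \ref{BU}. Choose a neighbourhood $V$ of zero such that $|F(ux)-F(x)|\le1/4$ for all $x\in X$ and all sums $u$ of at most $nm$ elements of $V$. Write $g=v_1+\dots+v_M$ with $v_i\in V\cap G[m]$, and fix $x_0\in X$.

A point $t_1a_1+\dots+t_na_n$ of the join defines a step function $f:[0,M)\to\Z(m)$, which takes the values $a_1,\dots,a_n$ on consecutive intervals of lengths $Mt_1,\dots,Mt_n$. Put
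$$
u_f(\theta)=\sum_{i=1}^Mf(i-1+\theta)v_i\quad(0\le\theta<1),\qquad
\Phi(f)=\int_0^1F(u_f(\theta)x_0)\,d\theta .
$$
The measure of $\{u_f\ne u_{f'}\}$ is at most that of $\{f\ne f'\}$, so $\Phi$ is continuous on the join. The function $f$ is constant on all but at most $n-1$ of the intervals $[i-1,i)$. Hence $u_f(\theta)-u_f(0)$ is a sum of at most $nm$ elements of $V$, and $|\Phi(f)-F(u_f(0)x_0)|\le1/4$. Since $u_{f+1}=u_f+g$, we get $|\Phi(f+1)-\Phi(f)|\ge1/2$. Subtracting its mean from the family $(\Phi(f+j))_{j\in\Z(m)}$ therefore gives an equivariant map to $W\setminus\{0\}$, a contradiction.
\end{proof}

\begin{corollary}\label{bounded}
A bounded MinAP group is extremely amenable.
\end{corollary}

\begin{proof}
If $G=G[m]$, then $\langle V\cap G[m]\rangle=\langle V\rangle=G$ for every neighbourhood $V$ of zero.
\end{proof}

For unbounded groups Lemma \ref{small} leads to a restriction on the cardinality.

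\begin{proposition}\label{card}
If a non-trivial MinAP group $G$ has a free flow, then $mG$ is infinite and $|G|\le2^{2^{|mG|}}$ for every $m\ge1$.
\end{proposition}

\begin{proof}
Let $N=G[m]$ and $\sigma=|G/N|=|mG|$. If $\sigma$ is finite, then the closed subgroup $N$ is open, so $G=N$. This contradicts Corollary \ref{bounded}. Thus $\sigma$ is infinite.

For a neighbourhood $V$ of zero, let $N_V=\langle(V-V)\cap N\rangle$ and $Q_V=G/N_V$. Let $\pi_V:G\to Q_V$ and $\rho_V:Q_V\to G/N$ be the canonical maps. Lemma \ref{small} gives $\bigcap_VN_V=\{0\}$. By the definition of $N_V$, the map $\rho_V$ is injective on $\pi_V(V)$. This set generates $Q_V$, so $|Q_V|\le\sigma$. Consequently, the triples $(Q_V,\rho_V,\pi_V(V))$ fall into at most $2^\sigma$ isomorphism classes.

Suppose that $V$ and $V'$ give isomorphic triples. That is, some isomorphism $\psi:Q_V\to Q_{V'}$ satisfies $\rho_{V'}\psi=\rho_V$ and $\psi(\pi_V(V))=\pi_{V'}(V')$. For $x\in V\cap V'$, the elements $\psi\pi_V(x)$ and $\pi_{V'}(x)$ lie in $\pi_{V'}(V')$ and have the same image under $\rho_{V'}$, so they coincide. As $V\cap V'$ generates $G$, we obtain $\psi\pi_V=\pi_{V'}$, whence $N_V=N_{V'}$.

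So there are at most $2^\sigma$ different subgroups $N_V$. Each has index at most $\sigma$, and their intersection is trivial. Therefore $|G|\le\sigma^{2^\sigma}=2^{2^\sigma}$.
\end{proof}

\section{Characterization of the groups having MinAP topologies with non-trivial flows}

The necessary conditions of Section \ref{S:nec} are also sufficient. The first theorem solves Problem \ref{P2}(i).

\begin{theorem}\label{T1}
For an abelian group $G$, the following are equivalent:
\begin{itemize}
\item[(a)] $G$ admits a MinAP group topology that is not extremely amenable;
\item[(b)] $G$ is unbounded.
\end{itemize}
\end{theorem}

The second one solves Problem \ref{P2}(ii).

\begin{theorem}\label{T2}
For an infinite abelian group $G$, the following are equivalent:
\begin{itemize}
\item[(a)] $G$ admits a MinAP group topology with a free flow;
\item[(b)] $|G|\le2^{2^{|mG|}}$ for every integer $m\ge1$.
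\end{itemize}
\end{theorem}

Both theorems are proved in Section \ref{S:proofs}. A cardinal condition of the same shape occurs in the work of Dikranjan and Shakhmatov on potential density \cite{DSH}.

\begin{example}
\begin{itemize}
\item[(i)] Condition (b) of Theorem \ref{T2} holds for all non-trivial torsion-free groups, all non-trivial divisible groups, and all unbounded groups of size at most $2^\cont$. In particular it holds for $\Z$, $\Z(p^\infty)$, $\Q/\Z$, $\bigoplus_p\Z(p)$ and $\bigoplus_n\Z(p^n)$.
\item[(ii)] For every cardinal $\tau$, the group $\Z\oplus\Z(2)^{(\tau)}$ has a MinAP topology that is not extremely amenable. It has a MinAP topology with a free flow exactly when $\tau\le2^\cont$.
\end{itemize}
\end{example}

The case $G=\Z$ answers both questions of Problem \ref{P1} affirmatively. By an observation of Glasner \cite{Gl,Pe}, it also yields a syndetic set $A\subseteq\Z$ such that $A-A$ is not a Bohr neighbourhood of zero.

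To treat all groups at once, we need a single example with many elements of every finite order. The next theorem provides it.

\begin{theorem}\label{T3}
There is a non-trivial Polish abelian group $\G$ with the following properties:
\begin{itemize}
\item[(a)] $\G$ is MinAP;
\item[(b)] $\G$ has a free minimal metrizable flow;
\item[(c)] $\G$ contains an increasing sequence of tori with dense union.
\end{itemize}
\end{theorem}

By Lemma \ref{generic} below, $\G$ is monothetic, and it contains a dense copy of each Pr\"ufer group. Dense increasing unions of compact subgroups are the setting in which Gromov and Milman \cite{GM} derived extreme amenability from concentration of measure. Theorem \ref{T3} shows that the absence of characters is no substitute for concentration.

Here is the plan of the paper. Sections \ref{S:field} and \ref{S:blocks} produce maps that behave like a character along one line of a torus, although all characters with comparable continuity vanish on that line. Section \ref{S:lens} uses lens spaces to attach such maps to a circle while keeping the circle action exact. This is the step that makes torsion groups accessible. Section \ref{S:G} iterates it and proves Theorem \ref{T3}. Sections \ref{S:dense} and \ref{S:proofs} follow the strategy of \cite{DS}, with $\G$ in place of the Hartman--Mycielski group of $\T$.

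\section{Functions without critical points}\label{S:field}

For $K\ge2$ let
$$
S_K=\{z\in\C^K:\|z\|_1=|z_1|+\dots+|z_K|=1\}.
$$
For a finite set $I$, the groups $\R^I$ and $\T^I$ act on $S_2^I$ by $(v\cdot z)_i=e(v_i)z_i$. If $\zeta=re(t)$ with $r\ge0$, we put $\zeta^{[j]}=re(jt)$. This operation is continuous on $\C$, and we apply it to vectors coordinatewise. In this section $|\cdot|$ is the Euclidean norm of a vector or a matrix.

The next lemma gives a map that hardly depends on any single coordinate but always varies along a three-dimensional subgroup. It is essential that $l$, $C$ and $\J$ do not depend on $\eta$.

\begin{lemma}\label{field}
There are an integer $l$, a constant $C$ and a compact set $\J$ of non-zero real $l\times3$ matrices with the following property. For every $\eta>0$ there are a finite set $\M$, a linear map $\beta:\R^3\to\R^\M$ and continuous maps $\Phi:S_2^\M\to\R^l$ and $J:S_2^\M\to\J$ such that:
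\begin{itemize}
\item[(a)] for all $z\in S_2^\M$ and $v\in\R^3$,
$$
|\Phi(\beta(v)\cdot z)-\Phi(z)-J(z)v|\le C|v|^2,\qquad|J(\beta(v)\cdot z)-J(z)|\le C|v|;
$$
\item[(b)] if $z$ and $z'$ differ in one coordinate only, then $|\Phi(z)-\Phi(z')|\le\eta$ and $|J(z)-J(z')|\le\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a smooth probability density $\kappa$ on $\R^3$ supported in the ball of radius $1/4$. If $D$ is $1$-Lipschitz, then $E=\kappa*D$ satisfies $|E-D|\le1/4$ and $|\nabla E|\le1$, and $\nabla E$ is $C_0$-Lipschitz with $C_0$ depending on $\kappa$ only. Fix a finite set $\mathcal N\subseteq\R^3$ such that each point of the closed unit ball is within $1/(4C_0)$ of $\mathcal N$. Let $l=2|\mathcal N|$. Let $\J$ consist of the $l\times3$ matrices whose rows have norm at most $1$, with some row of norm at least $1/4$.

For a positive integer $B$, let $\M=\{B+1,\dots,2B\}^3$. For $z\in S_2^\M$ consider the trigonometric polynomial
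$$
p_z(v)=\re\sum_{m\in\M}\left(z_{m,1}\,e(m\cdot v)+z_{m,2}^{[2]}\,e(2m\cdot v)\right).
$$
The frequencies $\pm m,\pm2m$ are non-zero and pairwise distinct. So $p_z$ has mean zero, and
$$
\|p_z\|_\infty^2\ge\|p_z\|_2^2=\frac12\sum_{m\in\M}\left(|z_{m,1}|^2+|z_{m,2}|^2\right)\ge\frac{B^3}4 .
$$
Bernstein's inequality gives $|\nabla p_z|\le8\sqrt3\pi B\|p_z\|_\infty\le44B\|p_z\|_\infty$. Put
$$
W=440B,\qquad q_z(v)=\frac{p_z(v/W)}{\|p_z\|_\infty},\qquad\beta(v)=\left(\frac{m\cdot v}W\right)_{m\in\M}.
$$
Then $q_z$ is $\frac1{10}$-Lipschitz and $W\Z^3$-periodic, $\max q_z-\min q_z\ge1$, and $q_{\beta(v)\cdot z}=q_z(\,\cdot+v)$. If $z$ and $z'$ differ in one coordinate, then $\|p_z-p_{z'}\|_\infty\le2$, and so
\begin{equation}\label{influence}
\|q_z-q_{z'}\|_\infty\le8B^{-3/2}.
\end{equation}

Now take the classical $1$-Lipschitz envelopes
$$
D_z^\pm(v)=\min_{u\in\R^3}\left(|u|\pm10W\,q_z(v+u)\right).
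$$
Let $u_\pm$ be minimizers for $v=0$. We claim that $|u_+|\ge1$ or $|u_-|\ge1$. The function $q_z$ attains its minimum and its maximum in the ball of radius $W$. Comparison with these points gives
$$
q_z(u_+)\le\min q_z+\tfrac1{10}\quad\mbox{and}\quad q_z(u_-)\ge\max q_z-\tfrac1{10}.
$$
Hence $q_z(u_-)-q_z(u_+)\ge8/10$, so $|u_--u_+|\ge8$. This proves the claim.

Choose the sign with $|u_\pm|\ge1$, and let $u=u_\pm/|u_\pm|$. Then $D_z^\pm(u)\le D_z^\pm(0)-1$. So $E_z^\pm=\kappa*D_z^\pm$ drops by at least $1/2$ along the unit segment $[0,u]$. Thus $|\nabla E_z^\pm|\ge1/2$ at a point of this segment, and $|\nabla E_z^\pm|\ge1/4$ at a point of $\mathcal N$.

Let $\Phi(z)$ be the list of the $l$ numbers $E_z^\pm(v_0)$, $v_0\in\mathcal N$. Let $J(z)$ be the matrix with the rows $\nabla E_z^\pm(v_0)$. We have just shown that $J(z)\in\J$. Since $E^\pm_{\beta(v)\cdot z}=E_z^\pm(\,\cdot+v)$, item (a) holds with $C=\sqrt l\,C_0$. Finally,
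$$
\|D_z^\pm-D_{z'}^\pm\|_\infty\le10W\|q_z-q_{z'}\|_\infty\quad\mbox{for all }z,z',
$$
and the resulting changes of $\Phi$ and $J$ are at most a constant multiple of the right-hand side. So $\Phi$ and $J$ are continuous. By \eqref{influence}, one coordinate changes them by $O(B^{-1/2})$, which gives (b) for large $B$.
\end{proof}

\section{Approximate eigenfunctions far from all characters}\label{S:blocks}

For a continuous map $w:S_2^n\to S_K$ and $v\in\R^n$, let
$$
\Delta_w(v)=\max_z\|w(v\cdot z)-w(z)\|_1 .
$$

\begin{definition}
An \emph{$\eps$-block with values in $S_K$} consists of an integer $n$, a vector $g\in\R^n$ and a continuous map $w:S_2^n\to S_K$ such that:
\begin{itemize}
\item[(B1)] $\|w(sg\cdot z)-e(s)w(z)\|_1\le\eps$ for all $z$ and all $s\in[0,1]$;
\item[(B2)] if $\xi\in\Z^n$ and $\|\xi\cdot v\|\le1/10$ for every $v$ with $\Delta_w(v)\le\eps$, then $\xi\cdot g=0$.
\end{itemize}
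\end{definition}

Our aim is to find $\eps$-blocks with values in $S_2$ for all $\eps>0$. We start with a consequence of Kronecker's theorem.

\begin{lemma}\label{Kron}
Let $Q\ge2$ be an integer, $M=Q^3$, and let $P$ be a real $3\times M$ matrix with algebraically independent entries. For every non-zero $\nu\in\R^3$, the closure of $\Z^M+\R P^{\mathsf T}\nu$ contains a vector $\lambda$ having $Q$ coordinates equal to $1/Q$ and all other coordinates zero.
\end{lemma}

\begin{proof}
Let $N=\{k\in\Z^M:\nu\cdot Pk=0\}$. By Kronecker's theorem, the closure in question is $\{\lambda:\lambda\cdot N\subseteq\Z\}$. If $k_1,k_2,k_3\in N$ were linearly independent, then $\det(Pk_1,Pk_2,Pk_3)=0$ would be a non-trivial integer polynomial relation between the entries of $P$. So $N$ is generated by two vectors $k'$ and $k''$, possibly zero. The pair $(k_i',k_i'')$ takes at most $Q^2$ values modulo $Q$, so it is constant modulo $Q$ on some set of $Q$ indices. Let $\lambda$ be $1/Q$ on this set and zero elsewhere. Then $\lambda\cdot k'$ and $\lambda\cdot k''$ are integers.
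\end{proof}

\begin{lemma}\label{blockK}
Let $K=2^{3l+1}$, with $l$ as in Lemma \ref{field}. For every $\eps>0$ there is an $\eps$-block with values in $S_K$.
\end{lemma}

\begin{proof}
Let $\delta=\eps/20$. Fix an integer $Q\ge\max\{2,1/\delta\}$, and take $M$ and $P$ as in Lemma \ref{Kron}.

\smallskip
\emph{Step 1. A partition of unity on $\J$.} Each $A\in\J$ has a non-zero row. So Lemma \ref{Kron} gives $t\in\R^l$, $a\in\Z^M$ and a vector $\lambda$ of the form described there such that
\begin{equation}\label{chart}
\|a-P^{\mathsf T}A^{\mathsf T}t-\lambda\|_1<\delta .
\end{equation}
This condition is open in $A$. By compactness there is $b>0$ such that a single triple $(t,a,\lambda)$ works on any subset of $\J$ of diameter at most $2b$ in the maximum norm. Denote the entries of $A$ by $A_1,\dots,A_{3l}$, and for $c\in\Z^{3l}$ put
$$
\psi_c(A)=\prod_{r=1}^{3l}\max\{0,\,1-|A_r/b-c_r|\}.
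$$
These Lipschitz functions sum to $1$. At any point, at most one of them is positive in each class of indices modulo $2$. Let $\CC$ be the finite set of those $c$ for which $\psi_c$ does not vanish identically on $\J$. For $c\in\CC$ choose $(t_c,a_c,\lambda_c)$ satisfying \eqref{chart} for all $A\in\J$ with $\psi_c(A)>0$.

\smallskip
\emph{Step 2. The map $w$.} We shall choose a large $\rho$, and after it a small $\eta$. Let $\M,\beta,\Phi,J$ be given by Lemma \ref{field} for this $\eta$, and let $n=|\CC|+|\M|$. We regard $\Phi$ and $J$ as functions on $S_2^n=S_2^\CC\times S_2^\M$ depending on the second factor only. Write $\C^K$ as the sum of $2^{3l}$ copies of $\C^2$, indexed by the classes modulo $2$. Let $\iota_c$ embed $\C^2$ as the copy given by the class of $c$. Define
$$
y_c(z)=e(-\rho\,t_c\cdot\Phi(z))\,z_c\in S_2,\qquad w(z)=\sum_{c\in\CC}\psi_c(J(z))\,\iota_c(y_c(z)).
$$
The non-zero summands lie in different copies of $\C^2$, so $w(z)\in S_K$. Given real numbers $\alpha_c$, let $w^\alpha(z)$ be the same sum with the $c$-th summand multiplied by $e(\alpha_c)$. For all $z,z'$ we have
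\begin{equation}\label{compare}
\|w(z')-w^\alpha(z)\|_1\le\sum_{c}|\psi_c(J(z'))-\psi_c(J(z))|
+\max_{\psi_c(J(z))>0}\|y_c(z')-e(\alpha_c)y_c(z)\|_1 .
\end{equation}
Define a linear map $\gamma:\R^M\to\R^\CC\times\R^\M$ and the vector $g$ by
$$
\gamma(u)=\left((a_c\cdot u)_{c\in\CC},\ \beta(Pu/\rho)\right),\qquad g=\gamma(1,\dots,1).
$$

\smallskip
\emph{Step 3. The choice of $\rho$.} Let $\|u\|_\infty\le1$ and $z'=\gamma(u)\cdot z$. By Lemma \ref{field}(a), $y_c(z')=e(\theta_c)y_c(z)$, where
$$
\left|\theta_c-\left(a_c-P^{\mathsf T}J(z)^{\mathsf T}t_c\right)\cdot u\right|\le C|t_c||Pu|^2/\rho ,
$$
and $|J(z')-J(z)|\le C|Pu|/\rho$. These bounds do not involve $\eta$. Using \eqref{chart}, choose $\rho$ so large that $|\theta_c-\lambda_c\cdot u|\le2\delta$ whenever $\psi_c(J(z))>0$, and that the sum on the right of \eqref{compare} is at most $\delta$. Then
$$
\|w(\gamma(u)\cdot z)-w^\alpha(z)\|_1\le(1+4\pi)\delta,\quad\mbox{where }\alpha_c=\lambda_c\cdot u .
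$$
For $u=(s,\dots,s)$, all $\alpha_c$ equal $s$. This gives (B1). For $u=s\mathbf e_i$, where $\mathbf e_i$ is a basis vector of $\R^M$ and $s\in[0,1]$, we have $|\alpha_c|\le1/Q\le\delta$. Hence
\begin{equation}\label{segments}
\Delta_w(s\gamma(\mathbf e_i))\le(1+6\pi)\delta\le\eps\qquad(0\le s\le1).
\end{equation}

\smallskip
\emph{Step 4. The choice of $\eta$.} Suppose that $z$ and $z'$ differ only in one coordinate $m\in\M$. By Lemma \ref{field}(b), the right-hand side of \eqref{compare} with $\alpha=0$ is at most $C'\eta$, where $C'$ depends only on $\rho$ and the data of Step 1. Choose $\eta\le\eps/C'$. Then $\Delta_w\le\eps$ on the whole $m$-th coordinate axis.

It remains to check (B2). Let $\xi$ be as in its hypothesis. By the previous paragraph, $\|s\xi_m\|\le1/10$ for all real $s$, so $\xi_m=0$ for every $m\in\M$. It follows that $\xi\cdot\gamma(\mathbf e_i)=\sum_c\xi_ca_{c,i}$ is an integer. By \eqref{segments}, this integer is zero. Summing over $i$, we get $\xi\cdot g=0$.
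\end{proof}

We now lower $K$ to $2$ by passing to a higher frequency. The functions $D_\pm$ below serve as local time coordinates. Local sections play a similar role in the Bebutov--Kakutani theorem; see \cite{GJT}.

\begin{lemma}\label{two}
For $K\ge2$ and $\eps>0$ there are $N\ge1$ and a continuous map $\omega:S_K\to S_2$ such that $\|\omega(e(s/N)z)-e(s)\omega(z)\|_1\le\eps$ for all $z\in S_K$ and $s\in[0,1]$.
\end{lemma}

\begin{proof}
Let $x_z(s)=\re\sum_{j=1}^Kz_j^{[j]}e(js)$, so that $x_{e(t)z}=x_z(\,\cdot+t)$. This function is $2\pi K$-Lipschitz, and it has mean zero and $L^2$-norm at least $(2K)^{-1/2}\ge1/K$. So $|x_z(s)-x_z(0)|\ge1/(2K)$ for some $s\in[0,1]$. Put
$$
D_\pm(z)=\min_{s\ge0}\left(s\pm4Kx_z(s)\right),\qquad\Gamma_\pm(z)=\pm4Kx_z(0)-D_\pm(z).
$$
The minima are attained in $[0,1]$, so these functions are continuous. By the above, $\max\{\Gamma_+,\Gamma_-\}\ge1$.

Let $t_0=1/(2+16\pi K^2)$, and suppose that $\Gamma_\pm(z)>1/2$. For $|s|\le t_0$ we have
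$$
s\pm4Kx_z(s)\ge\pm4Kx_z(0)-\tfrac12>D_\pm(z).
$$
So the minimum does not change if it is taken over $s\ge t$, for any $t\in[0,t_0]$. This means that $D_\pm(e(t)z)=D_\pm(z)-t$ for such $t$.

Let $\chi_\pm$ be the functions $\max\{0,\Gamma_\pm-1/2\}$, normalized to have sum $1$. Define
$$
\omega=\left(\chi_+\,e(-ND_+),\ \chi_-\,e(-ND_-)\right).
$$
For $N\ge1/t_0$, the norm to be estimated is at most $\sum_\pm|\chi_\pm(e(s/N)z)-\chi_\pm(z)|$. This tends to zero uniformly as $N\to\infty$.
\end{proof}

\begin{proposition}\label{block}
For every $\eps>0$ there is an $\eps$-block with values in $S_2$.
\end{proposition}

\begin{proof}
Let $K$ be as in Lemma \ref{blockK}, and take $N$ and $\omega$ from Lemma \ref{two} for $\eps/2$. Choose $\eps'>0$ such that $\omega$ sends $\eps'$-close points to $\eps/2$-close points. If $(n,g,w)$ is an $\eps'$-block with values in $S_K$, then $(n,g/N,\omega\circ w)$ is an $\eps$-block with values in $S_2$.
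\end{proof}

\section{Lens spaces and exact circle actions}\label{S:lens}

We would like to multiply a point of $S_2$ by the value of a block and remain in $S_2$. No map $S_2\times S_2\to S_2$ is equivariant under the circle in each variable, because the square of the sum of the two generators of $H^2(S^2\times S^2;\Z)$ is not zero. This obstruction disappears if one circle is replaced by a finite subgroup and the other acts with a suitable weight.

\begin{lemma}\label{mult}
For every integer $q\ge2$ there is a continuous map $\varphi:S_2\times S_2\to S_2$ such that
$$
\varphi(e(1/q)w,z)=e(1/q)\varphi(w,z)\quad\mbox{and}\quad\varphi(w,e(t)z)=e(2qt)\varphi(w,z)
$$
for all $w,z\in S_2$ and $t\in\R$.
\end{lemma}

\begin{proof}
The space $S_2$ is equivariantly homeomorphic to $S^3$. The group $\Z(q)\times\T$ acts freely on $S_2\times S_2$. The quotient is the closed $5$-manifold $B=L\times S^2$, where $L=S^3/\Z(q)$. Let $\ell_k$ be the complex line bundle over $B$ associated with the character $(j,t)\mapsto e(j/q+kt)$. After normalization, a nowhere zero section of $\ell_{2q}\oplus\ell_{2q}$ is a map of the required kind.

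We have $c_1(\ell_k)=\alpha+k\beta$, where $\alpha$ comes from $H^2(L;\Z)\cong\Z(q)$ and $\beta$ comes from $H^2(S^2;\Z)$. Here $\alpha^2=\beta^2=0$ for reasons of dimension, and $q\alpha=0$. So the Euler class $(\alpha+q\beta)^2$ of $\ell_q\oplus\ell_q$ vanishes.

We now use obstruction theory \cite[Part III]{St}. As its Euler class is zero, $\ell_q\oplus\ell_q$ has a nowhere zero section over the $4$-skeleton of $B$. The remaining obstruction class of this section lies in $H^5(B;\pi_4(S^3))=H^5(B;\Z(2))$. The map $z\mapsto z^{[2]}$ induces a map $f:S^2\to S^2$ of degree $2$. Thus $\mathrm{id}\times f$ has degree $2$ and annihilates $H^5(B;\Z(2))$. By naturality of obstruction classes, the pull-back of $\ell_q\oplus\ell_q$ under $\mathrm{id}\times f$ has a nowhere zero section over all of $B$. This pull-back is $\ell_{2q}\oplus\ell_{2q}$.
\end{proof}

For $m\ge1$, let $L(m)$ be the quotient of $S_2$ by the group of $m$-th roots of unity. Fix a compatible metric $d$ on it. The circle $\T$ acts freely on $L(m)$ by
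$$
t\cdot[z]=[e(t/m)z].
$$
The map $[z]\mapsto z^{[m]}$ from $L(m)$ to $S_2=L(1)$ is $\T$-equivariant. The torus $\T^I$ acts on $L(m)^I$ coordinatewise.

\begin{proposition}\label{step}
Let $m\ge1$ and $q\ge2$ be coprime, let $m'=2qm$, and let $\delta>0$. There are an integer $n$ and a continuous map $\mu:L(m')\times L(m')^n\to L(m)$ with the following properties.
\begin{itemize}
\item[(a)] $\mu((t,0)\cdot x)=t\cdot\mu(x)$ for all $t\in\T$ and all $x$.
\item[(b)] Let $U=\{a\in\T\times\T^n:d(\mu(a\cdot x),\mu(x))\le\delta\mbox{ for all }x\}$. If $(b,\xi)\in\Z\times\Z^n$ and $\|(b,\xi)\cdot a\|\le1/10$ for all $a\in U$, then $q$ divides $b$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $\varphi$ from Lemma \ref{mult}. Choose $\eps>0$ such that $\|y-y'\|_1\le\eps$ implies $d([\varphi(y,z)],[\varphi(y',z)])\le\delta$ in $L(m)$ for all $z$. Let $(n,g,w)$ be an $\eps$-block with values in $S_2$. Define
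$$
\mu([z],[z_1],\dots,[z_n])=[\varphi(w(\bar z),z)],\qquad\mbox{where }\bar z=\left(z_1^{[m']},\dots,z_n^{[m']}\right).
$$
Multiplying $z$ by $e(t/m')$ multiplies $\varphi$ by $e(t/m)$. So $\mu$ is well defined and satisfies (a).

Let $(b,\xi)$ be as in (b). If $\Delta_w(v)\le\eps$, then $(0,v)\in U$. Thus (B2) gives $\xi\cdot g=0$. For $k=0,\dots,q$ put $a_k=(-km/q,\ kg/q)$. By the two identities of Lemma \ref{mult},
$$
\mu(a_k\cdot x)=\left[e(-k/q)\,\varphi\left(w\left(\tfrac kqg\cdot\bar z\right),z\right)\right]
=\left[\varphi\left(e(-k/q)\,w\left(\tfrac kqg\cdot\bar z\right),z\right)\right].
$$
By (B1), the first argument of $\varphi$ on the right is $\eps$-close to $w(\bar z)$. So $a_k\in U$, and therefore $\|kbm/q\|\le1/10$ for all $k$. Every non-trivial subgroup of $\T$ has an element of norm at least $1/3$. Hence $q$ divides $bm$, and so $q$ divides $b$.
\end{proof}

\section{A union of tori: Proof of Theorem \ref{T3}}\label{S:G}

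We construct finite sets $I_j$, integers $m_j$, spaces $X_j=L(m_j)^{I_j}$ with compatible metrics $d_j\le1$, and continuous maps $X_{j+1}\to X_j$. Let $I_0$ be a singleton and $m_0=1$.

Suppose that $X_0,\dots,X_j$ and the maps between them have been defined. Put $q_j=(j+1)m_j+1$. Choose $\delta_j>0$ such that any two points of $X_j$ that are $\delta_j$-close in every coordinate have $2^{-j}$-close images in $X_i$ for each $i\le j$. Apply Proposition \ref{step} to $m_j$, $q_j$ and $\delta_j$, obtaining $n_j$, $\mu_j$ and $U_j$. Let
$$
m_{j+1}=2q_jm_j,\qquad I_{j+1}=I_j\times\{0,1,\dots,n_j\}.
$$
Define $X_{j+1}\to X_j$ by applying $\mu_j$ to each of the rows $\{i\}\times\{0,\dots,n_j\}$, $i\in I_j$. Identify $i\in I_j$ with $(i,0)\in I_{j+1}$. Then $\T^{I_j}$ is a subgroup of $\T^{I_{j+1}}$, and the map $X_{j+1}\to X_j$ is $\T^{I_j}$-equivariant by Proposition \ref{step}(a).

Let $X$ be the inverse limit of the spaces $X_j$. It is a non-empty compact space with the metric $d_X(x,x')=\sum_j2^{-j}d_j(x_j,x_j')$. The torus $\T^{I_j}$ acts continuously on $X$: it acts on the coordinates $x_k$ with $k\ge j$, and these determine the earlier ones. These actions are compatible, so $\Theta=\bigcup_j\T^{I_j}$ acts on $X$.

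Suppose that $a\in\T^{I_{j+1}}$ belongs to $U_j$ on one row and vanishes on the other rows. By the choice of $\delta_j$,
\begin{equation}\label{tests}
\sup_{x\in X}d_X(a\cdot x,x)\le2^{-j}\sum_{i\le j}2^{-i}+\sum_{i>j}2^{-i}\le3\cdot2^{-j}.
\end{equation}

Choose a minimal non-empty closed $\Theta$-invariant set $Y\subseteq X$. Let $\G$ be the closure of the image of $\Theta$ in the Polish group $\Homeo(Y)$, which carries the topology of uniform convergence. Then $\G$ is a Polish abelian group, and $Y$ is a minimal flow of $\G$. No non-zero element of $\G$ acts trivially on $Y$, so this flow is free. The circle $\T^{I_0}$ acts freely on $X_0$, and hence on $Y$. Thus $\G$ is non-trivial. The images of the groups $\T^{I_j}$ are tori with dense union. This proves (b) and (c).

To prove (a), let $\chi:\G\to\T$ be a continuous homomorphism. It is continuous on each torus $\T^{I_j}$, so on $\Theta$ it has the form $\chi(a)=\sum_ib_ia_i$ with integers $b_i$, $i\in\bigcup_jI_j$. For all large $j$, continuity and \eqref{tests} give $\|\chi(a)\|\le1/10$ for all the elements $a$ considered in \eqref{tests}. By Proposition \ref{step}(b), $q_j$ divides $b_i$ for every $i\in I_j$ and all large $j$. Since $q_j\to\infty$, all $b_i$ are zero. So $\chi$ vanishes on a dense subgroup of $\G$, and $\chi=0$. \qed

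\section{Dense embeddings into powers of $\G$}\label{S:dense}

Let $\mathbb D$ be the largest divisible subgroup of $\G$. It contains a copy of $\T$. Call a family $\F$ of homomorphisms $H\to\mathbb D$ \emph{good} if its diagonal map $H\to\G^\F$ is injective and has dense image. Density means that every finite subfamily has dense image in the corresponding finite power of $\G$.

We use Mycielski's theorem \cite{My}: if $Z$ is a non-empty Polish space without isolated points and $R_k\subseteq Z^k$ is comeagre for each $k\ge1$, then there is a dense set $\F\subseteq Z$ of size $\cont$ such that every $k$-tuple of distinct elements of $\F$ lies in $R_k$. Category arguments on homomorphisms into tori, like the next one, also appear in \cite{MT}.

\begin{lemma}\label{generic}
Every countable unbounded group $H$ has a good family of size $\cont$. Moreover, $H$ is isomorphic to a dense subgroup of $\G$ if $H=\Z$ or $H=\Z(p^\infty)$.
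\end{lemma}

\begin{proof}
Let $D$ be the divisible hull of $H$; it is countable. We first show that, for every torus $T$, the homomorphisms $\phi$ with $\phi(H)$ dense in $T$ are dense in the compact group $\Hom(D,T)$. Write a non-trivial character of $T$ as $\chi=m\chi'$, where $m\geq1$ and $\chi':T\to\T$ is a split surjection. Every character of $H$ extends to $D$ and then lifts through $\chi'$. So the image of the homomorphism $\phi\mapsto\chi\circ\phi|_H$ is $m\widehat H$. This group is dual to $H/H[m]\cong mH$, and hence is infinite. The kernel is therefore a closed subgroup of infinite index, so it is nowhere dense. As $T$ has countably many characters, the Baire category theorem gives the claim.

Let $T_1\subseteq T_2\subseteq\dots$ be tori with dense union in $\G$, and let $Z$ be the closure of $\bigcup_j\Hom(D,T_j)$ in $\G^D$. It is a non-discrete Polish group consisting of homomorphisms $D\to\mathbb D$. For a non-empty open set $O\subseteq\G^k$, the set
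$$
\{(\phi_1,\dots,\phi_k)\in Z^k:(\phi_1,\dots,\phi_k)(H)\cap O\ne\emptyset\}
$$
is open. It is dense by the claim applied to the tori $T_j^k$, which meet $O$ for large $j$. So the set $R_k$ of tuples that map $H$ densely into $\G^k$ is comeagre. Take $\F$ from Mycielski's theorem. For each non-zero $h\in H$, the set $\{\phi\in Z:\phi(h)\ne0\}$ is non-empty and open, so it meets $\F$. Thus the restrictions of the members of $\F$ to $H$ form a good family. They are pairwise distinct by the definition of $R_2$.

Finally, each member of this family has dense, and hence infinite, image in $\G$. For $H=\Z$ or $H=\Z(p^\infty)$, every infinite quotient of $H$ is isomorphic to $H$.
\end{proof}

\begin{lemma}\label{sums}
Let $\sigma$ be an infinite cardinal and $H=\bigoplus_{s\in\sigma}H_s$, where each $H_s$ is countable and unbounded. Then $H$ has a good family of size $2^\sigma$.
\end{lemma}

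\begin{proof}
Let $\F_s$ be a good family for $H_s$ of size $\cont$. Extend its members by zero on the other summands, and pick $\phi_s\in\F_s$. By Hausdorff's theorem \cite[Lemma 7.7]{J}, there is a family $\mathcal A$ of $2^\sigma$ subsets of $\sigma$ such that $A_1\setminus(A_2\cup\dots\cup A_k)$ is infinite for all distinct $A_1,\dots,A_k\in\mathcal A$. For $A\in\mathcal A$ put $\phi_A=\sum_{s\in A}\phi_s$. The family $\bigcup_s\F_s\cup\{\phi_A:A\in\mathcal A\}$ has size $2^\sigma$ and separates the points of $H$.

Consider a finite subfamily consisting of $\phi_{A_1},\dots,\phi_{A_k}$ and some members of $\F_s$, where $s$ runs over a finite set $E$. Let $\Lambda$ be the closure of the image of $H$ under this subfamily. For each $i$ choose $s_i\in A_i$ outside $E$ and outside the other sets $A_j$. The image of $H_{s_i}$ is dense in the $A_i$-th coordinate axis, so $\Lambda$ contains these $k$ axes. The projection of $\Lambda$ to the remaining coordinates is dense, since each $\F_s$ is good. So $\Lambda$ is the whole product.
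\end{proof}

The last lemma is a version of the extension lemmas in \cite[Section 8]{DS}.

\begin{lemma}\label{extend}
Let $\tau$ be an infinite cardinal, and let $H$ be a subgroup of a group $G$ with $|H|\le\tau$ and $|G|\le2^\tau$. Every monomorphism $\phi:H\to\mathbb D^\tau$ extends to a monomorphism $G\to\mathbb D^\tau$.
\end{lemma}

\begin{proof}
Write $\mathbb D^\tau=D_0\oplus D_1$, where $D_0$ is a divisible hull of $\phi(H)$. Then $|D_0|\le\tau$. Since $\mathbb D^\tau$ contains $\T^\tau$, the torsion-free rank and all $p$-ranks of the divisible group $D_1$ are at least $2^\tau$. So there is a homomorphism $\phi_1:G\to D_1$ with kernel $H$. Extend $\phi$ to a homomorphism $\phi_0:G\to D_0$. Then $\phi_0+\phi_1$ is injective and extends $\phi$.
\end{proof}

\section{The general case: Proofs of Theorems \ref{T1} and \ref{T2}}\label{S:proofs}

A group $H$ is \emph{$w$-divisible} if $|mH|=|H|$ for all $m\ge1$. We need the following results of Dikranjan and Shakhmatov.

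\begin{fact}\label{DSfacts}
\begin{itemize}
\item[(i)] An uncountable $w$-divisible group $H$ contains a direct sum of $|H|$ unbounded groups \cite[Theorem 3.6]{DSM}.
\item[(ii)] Every unbounded group has the form $N\oplus H$, where $N$ is a bounded group admitting a MinAP group topology and $H$ is $w$-divisible \cite[Sections 7 and 11]{DS}.
\end{itemize}
\end{fact}

\noindent{\bf Proof of Theorem \ref{T2}.}
The implication (a)$\to$(b) is Proposition \ref{card}. Assume (b), and let $\sigma=\min_{m\ge1}|mG|$ and $\tau=2^\sigma$. Then $|G|\le2^\tau$. As $G$ is infinite, so is $\sigma$. We find a subgroup $H$ of $G$ of size $\sigma$ having a good family of size $\tau$.

\smallskip
\emph{Case 1.} $\sigma=\omega$. The group $G$ is unbounded, so it contains a countable unbounded subgroup $H$. Lemma \ref{generic} applies to $H$.

\smallskip
\emph{Case 2.} $\sigma>\omega$. Choose $m$ with $|mG|=\sigma$. By the minimality of $\sigma$, the group $mG$ is $w$-divisible. By Fact \ref{DSfacts}(i), it contains a direct sum $H$ of $\sigma$ countable unbounded groups. Lemma \ref{sums} applies to $H$.

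\smallskip
In both cases we obtain a monomorphism $H\to\mathbb D^\tau$ whose image is dense in $\G^\tau$. By Lemma \ref{extend}, it extends to $G$. So $G$ is isomorphic to a dense subgroup of the MinAP group $\G^\tau$, and the induced topology on $G$ is MinAP. If $Y$ is the free flow of $\G$ from Theorem \ref{T3}, then $Y^\tau$ is a free flow of $\G^\tau$, and hence of $G$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{T1}.}
The implication (a)$\to$(b) is Corollary \ref{bounded}. Let $G$ be unbounded, and write $G=N\oplus H$ as in Fact \ref{DSfacts}(ii). The group $H$ is infinite and $w$-divisible, so it satisfies condition (b) of Theorem \ref{T2}. Give $H$ a MinAP topology with a free flow $X$, and give $N$ any MinAP topology. The product topology on $G$ is MinAP. Through the projection $G\to H$, the group $G$ acts continuously on $X$ without fixed points, so it is not extremely amenable. \qed

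\end{document}
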